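\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem{quest}[thm]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Hb}{\mathrm{H}_b}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Ghat}{\widehat{G}}
\newcommand{\linf}{\ell^\infty}
\newcommand{\lalt}{\ell^\infty_{alt}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\bcd}{bcd}
\DeclareMathOperator{\inn}{in}
\DeclareMathOperator{\out}{out}

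\title{Bounded Betti Numbers of Finitely Generated Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The bounded cohomological dimension of a group $G$ is the supremum of the degrees $n$ with $\Hb^n(G,\R)\neq 0$. It has been an open problem whether this number can be finite and non-zero. We show that it takes every value $n\geq 2$. More generally, the dimensions of $\Hb^n(G,\R)$ may be prescribed freely in all degrees $n\geq 2$ at once, with $G$ generated by four elements. The groups act on trees with a dense set of branch points. We compute their bounded cohomology by constructing primitives from the pieces of a geodesic, adapting the method Heuer used for cup products in free groups.
\end{abstract}

\maketitle

\section{Introduction}

Every group $G$ satisfies $\Hb^0(G,\R)=\R$ and $\Hb^1(G,\R)=0$. In higher degrees, complete computations of bounded cohomology are rare, and little is known about the shape the answer can take. The coarsest measure of this shape is the \emph{bounded cohomological dimension}
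$$
\bcd(G)=\sup\{n \mid \Hb^n(G,\R)\neq 0\}.
$$
A basic problem, recorded by L\"oh \cite{Loeh}, is whether there is a group with $\bcd(G)\notin\{0,\infty\}$.

Both extremes are well populated. The dimension is zero for amenable groups, for compactly supported homeomorphism groups of $\R^n$ \cite{MM}, for mitotic and binate groups \cite{Loeh, FLMbinate}, and for lamplighter groups and Thompson's group $F$ \cite{MonodLamp}. It is infinite for the groups with large bounded cohomology constructed in \cite{Loeh, FLMfg}. It is also infinite for $\mathrm{Homeo}_+(S^1)$ and Thompson's group $T$, whose bounded cohomology is the polynomial ring on the Euler class \cite{MN, FLMbinate, MonodLamp}. Groups such as $\mathrm{SL}_2(\mathbb{Q})$ are expected to lie in between, in view of \cite{MonodFlat} and Monod's problem on semisimple Lie groups \cite[Problem A]{MonodICM}. To our knowledge, however, the literature contains no group for which this has been proved.

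We solve the problem, and show that the dimensions of the higher bounded cohomology groups obey no restrictions at all.

\begin{theorem}\label{thm:A}
Let $\beta_2,\beta_3,\ldots$ be any sequence in $\{0,1,2,\ldots\}\cup\{\infty\}$. There is a group $G$, generated by four elements, such that $\dim\Hb^n(G,\R)=\beta_n$ for all $n\geq 2$.

In particular, for every $n\geq 2$ there is a finitely generated group with $\bcd(G)=n$ whose bounded cohomology is $\R$ in degrees $0$ and $n$ and vanishes in all other degrees.
\end{theorem}

Theorem \ref{thm:A} will be deduced from a general formula. For a group $\Gamma$ acting on a set $S$, let $\lalt(S^2)$ be the space of bounded antisymmetric functions on $S^2$, put $\delta\phi(s,s')=\phi(s')-\phi(s)$, and consider the Banach $\Gamma$-module
$$
Z(S)=\lalt(S^2)/\delta\linf(S).
$$

\begin{theorem}\label{thm:B}
For $i=1,\ldots,m$ let $\Gamma_i$ be a countable group acting faithfully on a countable set $S_i$ with at least two elements. There is a group $G$, generated by four elements, with isomorphisms of vector spaces
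$$
\Hb^n(G,\R)\cong\bigoplus_{i=1}^m \Hb^{n-2}(\Gamma_i,Z(S_i))\qquad\text{for all } n\geq 2.
$$
\end{theorem}

For instance, $\Z/3$ acting on three points already gives a group with $\bcd(G)=2$.

The starting point is an idea of Heuer \cite{Heuer}. He cuts the geodesics of a free group into pieces and considers quasimorphisms that are sums over these pieces. He then obtains bounded primitives for their cup products by imitating, one piece at a time, the proof that free groups have no higher cohomology. Related vanishing theorems are in \cite{BMcup, AB, BF}. We apply the idea to trees in which the pieces are dense in every geodesic and any two open segments look the same. There the construction gives a bounded primitive for \emph{every} invariant cocycle of degree at least three; see Subsection \ref{subsec:idea} and Theorem \ref{thm:C}.

Several other ingredients are borrowed. Our groups are variants of the kaleidoscopic groups of Duchesne, Monod and Wesolek \cite{DMW}, who constructed $2$-cocycles on them from antisymmetric functions on pairs of directions. The complex of aligned tuples is due to Bucher and Monod \cite{BMaligned}. Computing bounded cohomology from the orbits of an action with boundedly acyclic stabilisers follows \cite{MN, FLMbinate}, and the acyclicity of our stabilisers rests on Monod's theorem on lamplighters \cite{MonodLamp}. Finite generation uses a commutator argument of Neumann and Neumann \cite{NN} and Galvin \cite{Galvin}.

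We do not address finite presentability or the multiplicative structure.

\begin{quest}
Is there a finitely presented group with $0<\bcd(G)<\infty$? Which graded algebras are of the form $\Hb^*(G,\R)$?
\end{quest}

\subsection*{Organisation}
Section \ref{sec:prelim} collects the facts on bounded cohomology that we need. Section \ref{sec:trees} introduces labelled trees and constructs finitely generated \emph{rich} groups of automorphisms. Section \ref{sec:primitives} computes the bounded cohomology of every rich group in Theorem \ref{thm:C}. Theorems \ref{thm:A} and \ref{thm:B} are proved in Subsection \ref{subsec:AB}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and conventions}
All groups are discrete and all wreath products are restricted. We write $[x,y]=xyx^{-1}y^{-1}$. A permutation is \emph{supported in} a set if it fixes the complement pointwise. A \emph{module} is a real Banach space with a linear isometric action. The subspace $\delta\linf(S)\subset\lalt(S^2)$ is closed and isomorphic to $\linf(S)/\R$, so $Z(S)$ is a module.

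\subsection{Bounded cohomology}
For a $G$-module $V$, the bounded cohomology $\Hb^*(G,V)$ is the cohomology of the complex $C^n_b(G,V)=\linf(G^{n+1},V)^G$ with the homogeneous differential. A group is \emph{boundedly acyclic} if $\Hb^n(G,\R)=0$ for all $n\geq1$. A subgroup $H\leq G$ is \emph{co-amenable} if $G/H$ has a $G$-invariant mean. We use the following standard facts; see \cite{MonodBook, Frigerio}.

\begin{enumerate}
\item[(B1)] The functor $C_b^n(G,\cdot)\cong\linf(G^n,\cdot)$ preserves exact sequences of modules, by the open mapping theorem. Hence short exact sequences induce long exact sequences. Moreover, if $0\to\R\to V^0\to V^1\to\cdots$ is exact and $\Hb^n(G,V^p)=0$ for all $n\geq1$ and all $p$, then the complex $(V^*)^G$ computes $\Hb^*(G,\R)$.
\item[(B2)] If $Y\to G/H$ is a map of $G$-sets with fibre $Y_0$ over the trivial coset, then $\Hb^*(G,\linf(Y))\cong\Hb^*(H,\linf(Y_0))$, naturally in $Y$.
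\item[(B3)] Let $V$ be an $L$-module with $\Hb^n(L,V)=0$ for $n\geq1$, and let a group $A$ act trivially on $V$. Then $\Hb^*(A\times L,V)\cong\Hb^*(A,V^L)$. This follows from the double complex $\linf(A^{p+1}\times L^{q+1},V)^{A\times L}$.
\item[(B4)] Restriction to a co-amenable subgroup is injective on $\Hb^*(\cdot,\R)$.
\end{enumerate}

\subsection{Commuting conjugates}

\begin{thm}[Monod \cite{MonodLamp}]\label{thm:monod}
For every group $H$, the wreath product $H\wr\Z$ is boundedly acyclic.
\end{thm}

A group $N$ has \emph{commuting conjugates} if for every finitely generated $H\leq N$ there is $t\in N$ such that $H$ commutes with $t^nHt^{-n}$ for all $n\geq1$. We call a group \emph{tame} if it has a co-amenable subgroup with commuting conjugates. Both properties pass to direct sums. A group with a tame normal subgroup and amenable quotient is tame. The next lemma is a uniform form of a criterion from \cite{CFLM}.

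\begin{lemma}\label{lem:tame}
If every stabiliser of a $G$-set $Y$ is tame, then $\Hb^n(G,\linf(Y))=0$ for all $n\geq1$. In particular, tame groups are boundedly acyclic.
\end{lemma}

\begin{proof}
Fix $n\geq1$. There is a constant $K$ such that, for every finitely generated $H$, each bounded $n$-cocycle $c$ of $H\wr\Z$ has a primitive of norm at most $K\|c\|$. Otherwise there would be groups $H_1,H_2,\ldots$ requiring arbitrarily large constants. But all $H_k\wr\Z$ are retracts of $(\bigoplus_k H_k)\wr\Z$, which has such a constant by Theorem \ref{thm:monod} and the open mapping theorem.

Let $N$ have commuting conjugates and let $c$ be a bounded $n$-cocycle of $N$. The inclusion of a finitely generated subgroup $H\leq N$ factors through $H\wr\Z$. So $c|_H$ has a primitive of norm at most $K\|c\|$. A pointwise ultralimit over all such $H$ is a primitive of $c$ with the same bound.

Now let $N\leq G_y$ be co-amenable with commuting conjugates. The complexes $\linf(G^{*+1})^N$ and $C_b^*(N,\R)$ are homotopy equivalent, by maps and homotopies whose norms are bounded in terms of the degree alone. So every $G_y$-invariant bounded cocycle $c$ on $G^{n+1}$ has an $N$-invariant primitive of norm at most $K'\|c\|$, where $K'$ depends only on $n$. Averaging over $G_y/N$ makes this primitive $G_y$-invariant. Finally, $C^*_b(G,\linf(Y))$ is the $\linf$-product of the complexes $\linf(G^{*+1})^{G_y}$, with $y$ ranging over orbit representatives. The uniform bound gives the lemma.
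\end{proof}

\section{Trees}\label{sec:trees}

We now construct the groups. Subsections \ref{subsec:labelled} and \ref{subsec:rich} contain the definitions and the existence statement, Proposition \ref{prop:embed}. It is proved in Subsections \ref{subsec:collars} and \ref{subsec:fg}. Subsection \ref{subsec:aligned} describes the complex used in the computation.

\subsection{Labelled trees}\label{subsec:labelled}
\emph{Local data} $\D$ consist of finitely many pairs $(\Gamma_i,S_i)$, $i=0,\ldots,m$, where the countable group $\Gamma_i$ acts faithfully on the countable set $S_i$ and $|S_i|\geq2$. We always require
$$
(\Gamma_0,S_0)=(\Sym(3),\{1,2,3\}).
$$

\begin{defn}
A \emph{finite $\D$-tree} is a finite non-empty simplicial tree in which each vertex $v$ has a \emph{type} $i$, and the edges at $v$ are labelled injectively by elements of $S_i$. We write $(\Gamma_v,S_v)$ for $(\Gamma_i,S_i)$. For $w\neq v$, the \emph{direction} $d_v(w)\in S_v$ is the label at $v$ of the edge leading to $w$.

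A \emph{$\D$-tree} is a countable non-empty set $T$ of typed vertices with maps $d_v\colon T\setminus\{v\}\to S_v$, such that every finite subset lies in a \emph{subtree}. By a subtree we always mean a finite subset on which the types and directions are those of a finite $\D$-tree.

An \emph{isomorphism} of $\D$-trees is a type-preserving bijection $g$ together with \emph{local actions} $\sigma(g,v)\in\Gamma_v$ such that
$$
d_{gv}(gw)=\sigma(g,v)\,d_v(w)\qquad\text{for all } v\neq w.
$$
Isomorphisms are composed by the rule $\sigma(gh,v)=\sigma(g,hv)\sigma(h,v)$.
\end{defn}

A vertex $v$ lies \emph{between} $u$ and $w$ if $d_v(u)\neq d_v(w)$. Any three vertices have a median, and the subtrees are the finite non-empty sets closed under medians. The \emph{branch} at $v$ in direction $s$ is $B(v,s)=\{w\mid d_v(w)=s\}$. Note that $v\notin B(v,s)$.

\begin{defn}
A $\D$-tree is \emph{full} if
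\begin{enumerate}
\item[(F1)] every branch is non-empty, and
\item[(F2)] for all vertices $u\neq w$, all types $i$ and all $s\neq s'$ in $S_i$, there is a vertex $v$ of type $i$ with $d_v(u)=s$ and $d_v(w)=s'$.
\end{enumerate}
\end{defn}

Full trees exist: starting from one vertex, meet the countably many requirements in turn by attaching leaves and subdividing edges. In a full tree the local actions of an automorphism are determined by the underlying bijection, by (F1) and faithfulness.

\begin{lemma}\label{lem:full}
Let $T$ be a full tree.
\begin{enumerate}
\item Every isomorphism $f\colon F\to F'$ between subtrees extends to an automorphism of $T$ with the given local actions on $F$ and trivial local actions elsewhere.
\item $\Aut(T)$ acts faithfully on the vertices of type $0$.
\item For every finite set $F$ and every branch $B(v,s)$, there is a vertex $c\in B(v,s)\setminus F$ of type $0$ such that $d_c$ is constant on $F\cup\{v\}$.
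\end{enumerate}
\end{lemma}

\begin{proof}
(1) By a back-and-forth argument it suffices to extend $f$ to one more vertex $w$, using trivial local actions at the added vertices. Suppose that $w$ lies between adjacent vertices $u,u'$ of $F$. Then (F2) gives a vertex between $fu$ and $fu'$ with the type and labels of $w$. Suppose next that $w$ is attached to $u\in F$ in a direction $s$ not used by $F$. By (F1) and (F2), the branch $B(fu,\sigma(f,u)s)$ contains a vertex $w'$ of the type of $w$ with $d_{w'}(fu)=d_w(u)$. In the remaining case $w$ branches off from a vertex between two adjacent vertices of $F$, and we apply the two steps in turn.

(2) If $gv\neq v$, choose $x_1,x_2$ of type $0$ so that $v,x_1,x_2,gv$ lie on a path in this order. Then $x_1$ is between $v$ and $x_2$, but not between $gv$ and $x_2$. So $g$ does not fix both $x_1$ and $x_2$.

(3) Take a subtree containing $F$, $v$ and a vertex of $B(v,s)$. It has a leaf in $B(v,s)$. Choose $c$ in a direction at this leaf which the subtree does not use.
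\end{proof}

\subsection{Rich groups}\label{subsec:rich}
For $G\leq\Aut(T)$ and a subtree $F$, let $N_F(G)$ be the subgroup of elements that fix every vertex of $F$ with trivial local action.

\begin{defn}
A group $G\leq\Aut(T)$ is \emph{rich} if
\begin{enumerate}
\item[(R1)] $T$ is full,
\item[(R2)] every isomorphism between subtrees, with its local actions, extends to an element of $G$, and
\item[(R3)] $N_F(G)$ has commuting conjugates for every subtree $F$.
\end{enumerate}
\end{defn}

\begin{prop}\label{prop:embed}
Let $H$ be a countable group of automorphisms of a $\D$-tree $T_0$. There are a $\D$-tree $T\supset T_0$ and a rich group $G\leq\Aut(T)$, generated by four elements, such that $G$ contains $H$ and $H$ has the given action and local actions on $T_0$.
\end{prop}

\subsection{Collars}\label{subsec:collars}
Fix a full tree $U$ and distinct vertices $o_-,o_+\in U$. Let
$$
P=B(o_-,d_{o_-}(o_+))\cap B(o_+,d_{o_+}(o_-)).
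$$
Given any $\D$-tree $T$, we insert a copy $P_{v,s}$ of $P$ next to each vertex $v$ in each direction $s\in S_v$, with the end $o_-$ facing $v$. Formally, put $T^+=T\sqcup\bigsqcup_{v,s}P_{v,s}$, and let $r\colon T^+\to T$ be the retraction sending $P_{v,s}$ to $v$. For $v\in T$ and $x\in P_{v,s}$ set
$$
d_v(y)=\begin{cases} s' & \text{if } y\in P_{v,s'},\\ d_v(ry)&\text{if } ry\neq v,\end{cases}
\qquad
d_x(y)=\begin{cases} d^U_x(y) & \text{if } y\in P_{v,s},\\ d^U_x(o_+)&\text{if } ry\neq v \text{ and } d_v(ry)=s,\\ d^U_x(o_-)&\text{otherwise.}\end{cases}
$$
Every finite subset lies in a subtree, obtained by splicing subtrees of $P\cup\{o_\pm\}$ into a subtree of $T$. The tree $T^+$ is full. Indeed, every direction at every vertex contains a vertex of some copy of $P$. Also, the path between any two vertices begins with a copy of a path between two vertices of $P\cup\{o_\pm\}$, to which (F2) for $U$ applies.

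An automorphism $g$ of $T$ extends to $T^+$ by mapping $P_{v,s}$ identically onto $P_{gv,\sigma(g,v)s}$, with trivial local actions at the new vertices. This embeds $\Aut(T)$ in $\Aut(T^+)$.

Starting from $T_0$, put $T_{j+1}=T_j^+$. From now on let $T=\bigcup_jT_j$. This tree is full, and
$$
\Aut(T_0)\leq\Aut(T_1)\leq\cdots\leq\Aut(T).
$$
Let $\rho_j\colon T\to T_j$ be the iterated retraction. For $v\in T_j$ put $\St_j(v)=\rho_j^{-1}(v)$. These sets decrease with $j$ and meet every branch at $v$. The construction gives the following properties.
\begin{enumerate}
\item[(a)] If $v\neq w$ lie in $T_j$, then $\St_j(v)\subset B(w,d_w(v))$.
\item[(b)] An element $h\in\Aut(T_j)$ maps $\St_j(v)$ onto $\St_j(hv)$. If it fixes $v$ and the direction $s$ at $v$, then it is the identity on $\St_j(v)\cap B(v,s)$.
\end{enumerate}

\begin{lemma}\label{lem:displace}
Let $F\subset T_j$ be a subtree and $\Omega_{F,j}=T\setminus\rho_j^{-1}(F)$. There is an element $t_{F,j}\in N_F(\Aut(T_{j+1}))$ such that the sets $t_{F,j}^n\Omega_{F,j}$, $n\in\Z$, are pairwise disjoint.
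\end{lemma}

\begin{proof}
The group $\Aut(T_{j+1})$ commutes with $\rho_{j+1}$. So we may work in the full tree $T_{j+1}$ with the set $\Omega=T_{j+1}\setminus r^{-1}(F)$. The complement of $F$ splits into parts $C$ of two kinds. For each part we use Lemma \ref{lem:full}(1) to find an automorphism $t_C$ that fixes $F$ pointwise and has only trivial local actions.

First let $C=B(u,s)\cap B(u',s')$, where $u,u'$ are adjacent in $F$ and $s,s'$ label the edge joining them. Choose $a\in P_{u,s}$ and $b\in P_{u',s'}$ of type $0$, both seeing $u$ in direction $1$ and $u'$ in direction $2$. Then $\Omega\cap C\subset B(a,2)\cap B(b,1)$. Choose $t_C$ with $t_Ca=b$. Since $t_CB(a,2)=B(b,2)\subset B(a,2)$, we get $t_C^n(\Omega\cap C)\subset B(b,2)$ for all $n\geq1$. This is disjoint from $\Omega\cap C$.

Second, let $C=B(u,s)$, where $u\in F$ and $s$ is not used by $F$. Choose $a\in P_{u,s}$ of type $0$ seeing $o_-$ in direction $1$ and $o_+$ in direction $2$. Then $\Omega\cap C\subset B(a,2)$. Choose $b$ of type $0$ with $d_b(u)=1$ and $d_b(a)=3$, and choose $t_C$ with $t_Ca=b$. Since $B(a,2)\cup B(a,3)\subset B(b,3)=t_CB(a,3)$, we get $t_C^{-n}B(a,2)\subset B(a,3)$ for all $n\geq1$. Again the translates of $\Omega\cap C$ are disjoint.

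Each $t_C$ preserves $C$. Let $t_{F,j}$ equal $t_C$ on each $C$ and fix $F$. This is an automorphism, because the direction from a vertex of $C$ to a vertex outside $C$ is the direction to the vertex of $F$ through which the path leaves $C$.
\end{proof}

Let $\Ghat$ be the set of $g\in\Aut(T)$ with the following property: for every vertex $v$ there are $j$ and $h\in\Aut(T_j)$ such that $v\in T_j$ and $g=h$ on $\St_j(v)$. By (b), this is a group containing every $\Aut(T_j)$.

\begin{lemma}\label{lem:between}
There is a countable subgroup $G_0\leq\Ghat$ such that every group $G$ with $G_0\leq G\leq\Ghat$ is rich.
\end{lemma}

\begin{proof}
There are countably many isomorphisms between subtrees of $T$. By Lemma \ref{lem:full}(1), each extends to an element of some $\Aut(T_j)$. Let $G_0$ be generated by one such extension for each of them, together with all the elements $t_{F,j}$. Then $G$ satisfies (R1) and (R2). By (b), a finitely generated subgroup of $N_F(G)$ fixes $\rho_j^{-1}(F)$ pointwise for large $j$. So it is supported in $\Omega_{F,j}$, and it commutes with its conjugates by the non-zero powers of $t_{F,j}$. This is (R3).
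\end{proof}

\subsection{Finite generation}\label{subsec:fg}
A \emph{shadow} is a branch at a vertex of type $0$. By (R2), $\Ghat$ acts transitively on shadows. Write $\Ghat(Y)$ for the group of elements supported in $Y$.

Suppose that $k\in\Ghat$ fixes a vertex $v$ and a direction $s$ at $v$. The \emph{cut-off} of $k$ to $B(v,s)$ is the automorphism that equals $k$ on this branch and is the identity elsewhere. It lies in $\Ghat$. Indeed, for large $j$ it is the identity on $\St_j(v)$ by (b), and on any other $\St_j(w)$ it equals $k$ or the identity by (a).

\begin{claim}\label{claim:fragment}
Let $a\neq b$ be vertices of type $0$, and put $Y_1=B(a,d_a(b))$ and $Y_2=B(b,d_b(a))$. Then $\Ghat(Y_1)$ and $\Ghat(Y_2)$ generate $\Ghat$.
\end{claim}

\begin{proof}
We first write any $g\neq1$ as a product of elements supported in shadows. Choose $c$ of type $0$ with $gc\neq c$, and let $Y=B(c,d_c(gc))$. Then $Y\cap gY$ contains a branch. Indeed, if $c\notin gY$ then $gY\subset Y$. If $c\in gY$, take the third branch at a vertex of type $0$ between $c$ and $gc$.

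By Lemma \ref{lem:full}(3) there is $c'\in Y\cap gY$ of type $0$ that sees $c$ and $gc$ in the same direction $s'$. By (R2), some $k\in\Ghat$ fixes $c'$ with trivial local action and maps $c$ to $gc$ with local action $\sigma(g,c)$. Let $k'$ be its cut-off to $B(c',s')$. Then $k'^{-1}g$ fixes $c$ with trivial local action, so it is the product of its cut-offs to the three shadows at $c$.

Now let $g$ be supported in a shadow $Y=B(c,s)$. Apply Lemma \ref{lem:full}(3) to another branch at $c$. This gives a shadow $Y'=B(c',s')$ containing $Y$, $a$ and $b$. Since $Y_1\cup Y_2=T$, we may assume by symmetry that $c'\in Y_2$. By (R2), some $k\in\Ghat$ fixes $b$ with trivial local action and maps $c'$ to $a$. Its cut-off $k'\in\Ghat(Y_2)$ maps $Y'$ onto $Y_1$. Hence $k'gk'^{-1}\in\Ghat(Y_1)$.
\end{proof}

\begin{claim}\label{claim:two}
For every shadow $Y$, each countable subset of $\Ghat(Y)$ lies in a two-generator subgroup of $\Ghat$.
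\end{claim}

\begin{proof}
Say that $t\in\Ghat$ \emph{dissipates} a shadow $Y$ if the sets $t^nY$ are pairwise disjoint and every product $\prod_{n\in\Z}t^ng_nt^{-n}$ with $g_n\in\Ghat(Y)$ lies in $\Ghat$. Such a product is always an automorphism of $T$, since its factors are supported in disjoint branches.

As all shadows are conjugate, we may choose $Y$. Take distinct $v,w\in T_1$ of type $0$. Let $Y$ be a shadow at $w$ not containing $v$, and let $Y^+=B(v,d_v(w))\supset Y$. By (a), $Y\subset\Omega_{\{v\},1}$. The translates of $\Omega_{\{v\},1}$ under $t=t_{\{v\},1}$ are disjoint unions of fibres of $\rho_2$. So each $\St_j(x)$ with $j\geq2$ meets at most one of them, and therefore $t$ dissipates $Y$. So does the cut-off $u$ of $t$ to $Y^+$. By conjugacy, some $z\in\Ghat$ dissipates $Y^+$.

For $g\in\Ghat(Y)$, the element $g^*=\prod_{n\geq0}u^ngu^{-n}$ lies in $\Ghat(Y^+)$ and satisfies $g=[g^*,u]$. It thus suffices to show, for $h_1,h_2,\ldots\in\Ghat(Y^+)$, that all commutators $[h_l,h_{l'}]$ lie in one two-generator group. Put
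$$
f=\prod_{k\geq1}z^{-2^k}h_kz^{2^k},\qquad f_l=z^{2^l}fz^{-2^l}.
$$
For $l\neq l'$, the equation $2^l-2^k=2^{l'}-2^{k'}$ forces $k=l$ and $k'=l'$. So the supports of $f_l$ and $f_{l'}$ meet only inside $Y^+$, where these elements equal $h_l$ and $h_{l'}$. Hence $[h_l,h_{l'}]=[f_l,f_{l'}]\in\langle f,z\rangle$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:embed}]
By Claims \ref{claim:fragment} and \ref{claim:two}, the countable set $G_0\cup H$ lies in a four-generator subgroup $G$ of $\Ghat$. It is rich by Lemma \ref{lem:between}.
\end{proof}

\subsection{Aligned tuples}\label{subsec:aligned}
A tuple $(v_0,\ldots,v_p)$ of distinct vertices is \emph{aligned} if $v_k$ lies between $v_j$ and $v_l$ whenever $j<k<l$. The underlying sets of aligned tuples are subtrees, and they are the simplices of a simplicial complex. Its bounded oriented $p$-cochains form the space $W^p$ of bounded functions on aligned tuples with
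\begin{equation}\label{eq:sign}
f(v_p,\ldots,v_0)=(-1)^{p(p+1)/2}f(v_0,\ldots,v_p).
\end{equation}
The following is the version of \cite{BMaligned} that we need.

\begin{lemma}\label{lem:aligned}
The sequence $0\to\R\to W^0\to W^1\to\cdots$ is exact.
\end{lemma}

\begin{proof}
The aligned subsets of a subtree $F$ form a contractible complex. Indeed, the link of a leaf of $F$ is a cone with apex its neighbour, so the leaf may be removed.

Fix a vertex $o$. For a $p$-simplex $\alpha$ let $F_\alpha$ be the smallest subtree containing $\alpha$ and $o$. It has at most $p+3$ vertices and increases with $\alpha$. By induction on $p$ we obtain a contraction $h$ of the augmented chain complex, with $h(\alpha)$ supported on $F_\alpha$. There are only finitely many trees with at most $p+3$ vertices, so $\|h(\alpha)\|_1$ may be bounded in terms of $p$. The dual of $h$ is then a contraction of the sequence.
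\end{proof}

\section{Constructing the bounded primitives}\label{sec:primitives}

We will prove the following theorem.

\begin{theorem}\label{thm:C}
Let $G$ be a rich group of automorphisms of a $\D$-tree $T$. Then
$$
\Hb^n(G,\R)\cong\bigoplus_{i=0}^m\Hb^{n-2}(\Gamma_i,Z(S_i))\qquad\text{for all } n\geq2.
$$
\end{theorem}

\begin{exmp}\label{exmp:types}
For $|S|=3$ the module $Z(S)$ is one-dimensional, and $\Sym(3)$ acts on it by the sign. Finite groups have no bounded cohomology in positive degrees. So type $0$ contributes nothing to the sum. The pair $(\Z/3,\{1,2,3\})$ contributes $\R$ in degree $n=2$ and nothing else. The trivial group acting on $\N$ contributes the infinite-dimensional space $Z(\N)$ in degree $n=2$ and nothing else.
\end{exmp}

We explain the idea in Subsection \ref{subsec:idea} and give the proof in Subsection \ref{subsec:proofC}. In Subsection \ref{subsec:shift} we construct local data that contribute in higher degrees.

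\subsection{Idea of the proof}\label{subsec:idea}
This subsection is motivation only. Suppose that the groups $\Gamma_i$ are finite. A path makes a \emph{turn} $(s,s')$ at each interior vertex. We take the turns, up to the action of $\Gamma_i$, as the pieces of the path. An antisymmetric function $\lambda$ on pieces suggests a decomposable quasimorphism in the sense of \cite{Heuer}: the sum $\phi(u,w)$ of $\lambda$ over the pieces between $u$ and $w$. In a full tree this sum diverges, but its coboundary makes sense. On an aligned triple it is, up to sign, the value of $\lambda$ at the middle turn. This produces the classes in degree two.

On an aligned $5$-tuple with turns $b_1,b_2,b_3$, the cup product of two such cocycles is $\lambda(b_1)\mu(b_3)$. This is the coboundary of the bounded function $\lambda(b_1)\mu(b_2)$ on aligned $4$-tuples, in analogy with Heuer's theorem.

In a free group, a primitive for a general cocycle is a sum with one term for each piece of a geodesic. Heuer needs a continuity hypothesis to control such sums. For a rich group, (R2) implies that an invariant cochain sees only the turns at the vertices of the tuple, and not the segments joining them. So we can contract by inserting a single piece. The resulting primitive is always bounded. For infinite $\Gamma_i$ we also record frames at the vertices, which accounts for the shift by two in Theorem \ref{thm:C}.

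\subsection{Proof of Theorem \ref{thm:C}}\label{subsec:proofC}
Let $Y_{p,q}$ be the set of aligned tuples $(v_0,\ldots,v_p)$ together with a tuple of \emph{frames} $\underline\gamma_k\in\Gamma_{v_k}^{q+1}$ at each $v_k$. The group $G$ acts by
$$
g(v_k,\underline\gamma_k)=(gv_k,\sigma(g,v_k)\underline\gamma_k).
$$
Let $V^{p,q}\subset\linf(Y_{p,q})$ consist of the functions satisfying the reversal rule \eqref{eq:sign}. These spaces form a double complex. The differential $\delta$ omits a vertex together with its frames. The differential $\delta'$ omits the frame with a given index at all vertices at once.

Inserting the identity as a new first frame shows that $0\to W^p\to V^{p,0}\to V^{p,1}\to\cdots$ is exact. By Lemma \ref{lem:aligned}, the total complex of $V^{*,*}$ is a resolution of $\R$. The stabilisers of $Y_{p,q}$ are groups $N_F(G)$, and $V^{p,q}$ is a direct summand of $\linf(Y_{p,q})$. By (R3), Lemma \ref{lem:tame} and (B1),
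\begin{equation}\label{eq:tot}
\Hb^*(G,\R)\cong\mathrm{H}^*\big(\mathrm{Tot}\,(V^{*,*})^G\big).
\end{equation}

Fix $q$ and define sets of orbits for the diagonal actions:
$$
\mathcal{A}=\bigsqcup_i\Gamma_i\backslash(S_i\times\Gamma_i^{q+1}),\qquad
\mathcal{B}=\bigsqcup_i\Gamma_i\backslash\big(\{(s,s')\in S_i^2\mid s\neq s'\}\times\Gamma_i^{q+1}\big),\qquad
\mathcal{C}=\bigsqcup_i\Gamma_i\backslash\Gamma_i^{q+1}.
$$
For $b=[s,s',\underline\gamma]\in\mathcal B$ put $\inn b=[s,\underline\gamma]$, $\out b=[s',\underline\gamma]$ and $\bar b=[s',s,\underline\gamma]$. The maps $\inn,\out\colon\mathcal B\to\mathcal A$ are onto. Let $\pi\colon\mathcal A\to\mathcal C$ forget the direction.

For $p\geq1$, an element of $Y_{p,q}$ determines a \emph{word}
$$
w=(a_0,b_1,\ldots,b_{p-1},a_p)\in\mathcal A\times\mathcal B^{p-1}\times\mathcal A.
$$
Its $k$-th letter records the directions from $v_k$ to its neighbours in the tuple, and the frames at $v_k$. Every word occurs, by (F2). Two elements have the same word exactly when they are in the same $G$-orbit, by (R2). Likewise $G\backslash Y_{0,q}=\mathcal C$. For $p\geq2$ the face maps are
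$$
\partial_0w=(\out b_1,b_2,\ldots,b_{p-1},a_p),\qquad \partial_pw=(a_0,b_1,\ldots,b_{p-2},\inn b_{p-1}),
$$
and $\partial_k$ deletes $b_k$ for $0<k<p$. For $p=1$ they are $\partial_0w=\pi a_1$ and $\partial_1w=\pi a_0$.

Let $M^p$ be the space of all bounded functions on words of degree $p$, with $M^0=\linf(\mathcal C)$ and $\delta=\sum(-1)^k\partial_k^*$. The signed reversal in \eqref{eq:sign} is an involution of the complex $M^*$, and its fixed part is $(V^{*,q})^G$.

\begin{prop}\label{prop:primitive}
Every cocycle in $M^p$ with $p\geq3$ is a coboundary. Every cocycle in $M^2$ is cohomologous to a function of the middle letter alone.
\end{prop}

\begin{proof}
Fix a piece $b_*\in\mathcal B$. For a word $x$ of degree at least $1$, let $x'$ be obtained by inserting $b_*$ after the first letter. Let $f\in M^p$ be a cocycle with $p\geq2$, and put $f_1(x)=f(x')$ on words of degree $p-1$. For $w$ of degree $p$ we have $\partial_1w'=w$ and $\partial_{k+1}w'=(\partial_kw)'$ for $1\leq k\leq p$. So $\delta f(w')=0$ gives
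$$
f(w)+\delta f_1(w)=f(\partial_0w')+f((\partial_0w)').
$$
The right-hand side does not involve $a_0$. We may therefore assume that $f$ is independent of the first letter. Then the terms $\partial_0$ and $\partial_1$ cancel in $\delta f$.

If $p=2$, the cocycle identity now reads $f(a_0,b_1,a_3)=f(a_0,b_1,\inn b_2)$ for all $b_2$ and $a_3$. Hence $f$ depends only on the middle letter.

Let $p\geq3$. For a word $x$ of degree at least $2$, let $x''$ be obtained by inserting $b_*$ after the second letter. Put $f_2(x)=f(x'')$ on words of degree $p-1$. This function is bounded and independent of the first letter. We have $\partial_2w''=w$ and $\partial_{k+1}w''=(\partial_kw)''$ for $2\leq k\leq p$. So $\delta f(w'')=0$ gives
\[
f(w)=\sum_{k=2}^p(-1)^kf((\partial_kw)'')=\delta f_2(w).\qedhere
\]
\end{proof}

\begin{prop}\label{prop:rows}
The cohomology of $((V^{*,q})^G,\delta)$ is $\R$ in degree $0$, is $\bigoplus_iC_b^q(\Gamma_i,Z(S_i))$ in degree $2$, and vanishes in all other degrees. These identifications are compatible with $\delta'$.
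\end{prop}

\begin{proof}
A cocycle of degree $0$ is constant. Averaging over the involution in Proposition \ref{prop:primitive} gives the vanishing in degrees at least $3$. It also shows that each class of degree $2$ is represented by a function $\lambda$ of the middle letter with $\lambda(\bar b)=-\lambda(b)$. Every bounded function of this form is a cocycle.

Suppose that $\lambda=\delta u$, where $u(a_0,a_1)$ is bounded and antisymmetric. This means that
\begin{equation}\label{eq:u}
\lambda(b)=u(\out b,a_2)-u(a_0,a_2)+u(a_0,\inn b)\qquad\text{for all } a_0,b,a_2.
\end{equation}
Fix $a_*\in\mathcal A$ and put $\phi=u(\cdot,a_*)$. Setting $a_0=a_2=a_*$ gives $\lambda=\phi\circ\out-\phi\circ\inn$. Conversely, for any $\phi\in\linf(\mathcal A)$ this function is the coboundary of $u_\phi(a_0,a_1)=\phi(a_0)-\phi(a_1)$. So the cohomology in degree $2$ is
$$
\bigoplus_iC_b^q(\Gamma_i,\lalt(S_i^2))\big/\delta\, C_b^q(\Gamma_i,\linf(S_i)),
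$$
which is $\bigoplus_iC_b^q(\Gamma_i,Z(S_i))$ by (B1). This description is compatible with omitting frames.

For degree $1$, take $\lambda=0$ above. Then $\phi\circ\out=\phi\circ\inn$, so $\phi$ factors through $\pi$ and $u_\phi$ is a coboundary. The antisymmetric cocycle $u-u_\phi$ vanishes whenever one of its arguments is $a_*$. Applying \eqref{eq:u} to it with $\inn b=a_*$ shows that it is independent of its first argument. Hence $u=u_\phi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Consider the spectral sequence of the double complex in \eqref{eq:tot}, taking $\delta$ first. By Proposition \ref{prop:rows}, its second page has
$$
E_2^{0,0}=\R,\qquad E_2^{2,q}=\bigoplus_i\Hb^q(\Gamma_i,Z(S_i)),
$$
and all other terms vanish. Higher differentials decrease $p$ and increase $q$, so they are all zero.
\end{proof}

\subsection{Shifting the degree}\label{subsec:shift}
Call an action of a countable group $A$ on a countable set $X$ \emph{good} if it is faithful and transitive, any two points are exchanged by some element, and the stabilisers of points and of ordered pairs are tame.

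\begin{lemma}\label{lem:good}
A countable rich group acts in a good way on the vertices of type $0$.
\end{lemma}

\begin{proof}
Faithfulness is Lemma \ref{lem:full}(2). Transitivity and the exchange property follow from (R2), since $\Sym(3)$ is transitive on directions. The stabiliser of one or two vertices of type $0$ contains a group $N_F$ with finite index. It is therefore tame by (R3).
\end{proof}

Let $Q$ be the group of permutations of $\Z$ generated by the translations and the transpositions. It is an extension of $\Z$ by a locally finite group, so it is amenable. For a group $A$ acting on a set $X$ with base point $x_0$, put
$$
\Gamma(A)=\Big(\bigoplus_{k\in\Z}A\Big)\rtimes Q,\qquad
S(X)=\{(k,\xi)\mid k\in\Z,\ \xi\colon\Z\setminus\{k\}\to X,\ \xi(l)=x_0\text{ for almost all } l\}.
$$
The base group $\bigoplus A$ acts on the values of $\xi$ coordinatewise, and $Q$ permutes the coordinates. This action is faithful if $A$ acts faithfully on $X$. The construction respects inclusions and increasing unions of triples $(A,X,x_0)$.

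\begin{prop}\label{prop:shift}
If the action of $A$ on $X$ is good, then
$$
\Hb^n(\Gamma(A),Z(S(X)))\cong\Hb^{n+1}(A,\R)\qquad\text{for all } n\geq0.
$$
\end{prop}

\begin{proof}
Write $\Gamma=\Gamma(A)$ and $S=S(X)$. Call the set of points of $S$ with first entry $k$ the $k$-th \emph{block}. The stabiliser of the $0$-th block is $A\times L$, where $L=(\bigoplus_{l\neq0}A)\rtimes Q_0$ and $Q_0$ is the stabiliser of $0$ in $Q$. The factor $A$ acts trivially on this block.

In $L$, the stabiliser of one or two points of the $0$-th block is tame. Indeed, its intersection with the base group is a direct sum of stabilisers of points and pairs in $X$, and the quotient embeds in $Q$. Since $\Gamma$ is transitive on $S$, (B2), (B3) and Lemma \ref{lem:tame} give
\begin{equation}\label{eq:points}
\Hb^*(\Gamma,\linf(S))\cong\Hb^*(A,\R).
\end{equation}

We next show that
\begin{equation}\label{eq:pairs}
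\Hb^n(\Gamma,\lalt(S^2))=0\qquad\text{for all } n\geq0.
\end{equation}
The module is the direct sum of two parts, according to whether the two points lie in different blocks or in the same block.

Let $(k,\xi)$ and $(k',\xi')$ be points with $k\neq k'$. Their common stabiliser in the base group has the factor $A_{\xi'(k)}$ at $k$, the factor $A_{\xi(k')}$ at $k'$, and the factor $A_{\xi(l)}\cap A_{\xi'(l)}$ at every other $l$. So their common stabiliser in $\Gamma$ is tame. They are also exchanged by an element of $\Gamma$: apply the transposition of $k$ and $k'$, use transitivity in these two coordinates, and use the exchange property in the finitely many other coordinates where $\xi$ and $\xi'$ differ. Thus the first part has no cohomology in positive degrees by Lemma \ref{lem:tame}, and it has no non-zero invariant vectors.

By (B2), the cohomology of the second part is $\Hb^*(A\times L,V)$, where $V$ is the module of bounded antisymmetric functions on pairs in the $0$-th block. Lemma \ref{lem:tame} gives $\Hb^n(L,V)=0$ for $n\geq1$. Any two points of the block are exchanged by an element of $L$, so $V^L=0$. Now (B3) completes the proof of \eqref{eq:pairs}.

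Finally, $A\wr\Z$ is co-amenable in $\Gamma$. So $\Gamma$ is boundedly acyclic, by Theorem \ref{thm:monod} and (B4). Consider the exact sequences
$$
0\to\linf(S)/\R\to\lalt(S^2)\to Z(S)\to0,\qquad 0\to\R\to\linf(S)\to\linf(S)/\R\to0.
$$
Together with \eqref{eq:pairs} and \eqref{eq:points} they give, for $n\geq0$,
\[
\Hb^n(\Gamma,Z(S))\cong\Hb^{n+1}(\Gamma,\linf(S)/\R)\cong\Hb^{n+1}(\Gamma,\linf(S))\cong\Hb^{n+1}(A,\R).\qedhere
\]
\end{proof}

\subsection{Proof of Theorems \ref{thm:A} and \ref{thm:B}}\label{subsec:AB}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Add $(\Gamma_0,S_0)$ to the given pairs. Proposition \ref{prop:embed}, applied to the trivial group and a single vertex, gives a rich group generated by four elements. Apply Theorem \ref{thm:C}. Type $0$ contributes nothing, by Example \ref{exmp:types}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
For $k\geq2$ and a faithful action of a countable group $A$ on a countable pointed set $X$, let $\D_k(A,X)$ be the local data consisting of
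\begin{itemize}
\item the pair $(\Gamma_0,S_0)$,
\item $\beta_k$ copies of $(\Z/3,\{1,2,3\})$ if $\beta_k<\infty$, or one copy of $(1,\N)$ if $\beta_k=\infty$, and
\item the pair $(\Gamma(A),S(X))$.
\end{itemize}
Suppose that the action on $X$ is good and that $G$ is a rich group for $\D_k(A,X)$. Since $\Hb^1(A,\R)=0$, Theorem \ref{thm:C}, Example \ref{exmp:types} and Proposition \ref{prop:shift} give
\begin{equation}\label{eq:recursion}
\dim\Hb^2(G,\R)=\beta_k,\qquad\Hb^n(G,\R)\cong\Hb^{n-1}(A,\R)\quad\text{for } n\geq3.
\end{equation}

We construct, for all $k\geq2$ simultaneously, countable groups $G^k$ such that $G^k$ is rich for $\D_k(G^{k+1},X^{k+1})$. Here $X^k$ is the set of vertices of type $0$ in the tree $T^k$ on which $G^k$ acts.

At stage $0$, let $T^k_0$ be a single vertex of type $0$, which serves as the base point, and let $G_0^k$ be trivial. Suppose that stage $j$ has been constructed for all $k$, and let $X_j^k$ be the set of vertices of type $0$ in $T_j^k$. The action of $G_j^k$ on $X_j^k$ is faithful by Lemma \ref{lem:full}(2), or trivially so if $j=0$. Put
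$$
\D_{k,j}=\D_k(G_j^{k+1},X_j^{k+1}).
$$
These local data contain those used at the previous stage. So we may regard $T_j^k$ as a $\D_{k,j}$-tree, and $G_j^k$ as a group of automorphisms of it. Proposition \ref{prop:embed} gives a $\D_{k,j}$-tree $T_{j+1}^k\supset T_j^k$ and a countable rich group $G_{j+1}^k\geq G_j^k$.

Put $T^k=\bigcup_jT_j^k$ and $G^k=\bigcup_jG_j^k$. The union of the data $\D_{k,j}$ over $j$ is $\D_k(G^{k+1},X^{k+1})$. Each instance of (F1), (F2), (R2) or (R3) involves only finitely many vertices, labels and group elements, so it is satisfied at some finite stage. Hence $G^k$ is rich for these data.

By Lemma \ref{lem:good}, each $G^k$ acts on $X^k$ in a good way, so \eqref{eq:recursion} applies to every $G^k$. By Proposition \ref{prop:embed} there is also a rich group $G$ for $\D_2(G^3,X^3)$ that is generated by four elements. Then $\dim\Hb^2(G,\R)=\beta_2$. For $n\geq3$ we have
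$$
\Hb^n(G,\R)\cong\Hb^{n-1}(G^3,\R)\cong\cdots\cong\Hb^2(G^n,\R),
$$
which has dimension $\beta_n$.
\end{proof}

\begin{thebibliography}{CFLM23}

\bibitem[AB22]{AB} S.~Amontova and M.~Bucher, \emph{Trivial cup products in bounded cohomology of the free group via aligned chains}, Forum Math. 34 (2022).

\bibitem[BF26]{BF} M.~Bucher and R.~Frigerio, \emph{Cup products with volume classes in bounded cohomology}, arXiv:2611.32555.

\bibitem[BM18]{BMcup} M.~Bucher and N.~Monod, \emph{The cup product of Brooks quasimorphisms}, Forum Math. 30 (2018).

\bibitem[BM19]{BMaligned} M.~Bucher and N.~Monod, \emph{The bounded cohomology of $SL_2$ over local fields and $S$-integers}, Int. Math. Res. Not. (2019).

\bibitem[CFLM23]{CFLM} C.~Campagnolo, F.~Fournier-Facio, Y.~Lodha and M.~Moraschini, \emph{An algebraic criterion for the vanishing of bounded cohomology}, preprint, 2023.

\bibitem[DMW19]{DMW} B.~Duchesne, N.~Monod and P.~Wesolek, \emph{Kaleidoscopic groups: permutation groups constructed from dendrite homeomorphisms}, Fund. Math. 247 (2019).

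\bibitem[FLM23]{FLMbinate} F.~Fournier-Facio, C.~L\"oh and M.~Moraschini, \emph{Bounded cohomology and binate groups}, J. Aust. Math. Soc. 115 (2023).

\bibitem[FLM24]{FLMfg} F.~Fournier-Facio, C.~L\"oh and M.~Moraschini, \emph{Bounded cohomology of finitely generated groups: vanishing, non-vanishing, and computability}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 25 (2024).

\bibitem[Fri17]{Frigerio} R.~Frigerio, \emph{Bounded cohomology of discrete groups}, Mathematical Surveys and Monographs 227, Amer. Math. Soc., 2017.

\bibitem[Gal95]{Galvin} F.~Galvin, \emph{Generating countable sets of permutations}, J. London Math. Soc. (2) 51 (1995).

\bibitem[Heu20]{Heuer} N.~Heuer, \emph{Cup product in bounded cohomology of the free group}, Ann. Math. Qu\'e. 44 (2020); arXiv:1710.03193.

\bibitem[L\"oh17]{Loeh} C.~L\"oh, \emph{A note on bounded-cohomological dimension of discrete groups}, J. Math. Soc. Japan 69 (2017).

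\bibitem[MM85]{MM} S.~Matsumoto and S.~Morita, \emph{Bounded cohomology of certain groups of homeomorphisms}, Proc. Amer. Math. Soc. 94 (1985).

\bibitem[Mon01]{MonodBook} N.~Monod, \emph{Continuous bounded cohomology of locally compact groups}, Lecture Notes in Mathematics 1758, Springer, 2001.

\bibitem[Mon06]{MonodICM} N.~Monod, \emph{An invitation to bounded cohomology}, Proceedings of the International Congress of Mathematicians, Madrid 2006, Vol. II.

\bibitem[Mon22]{MonodLamp} N.~Monod, \emph{Lamplighters and the bounded cohomology of Thompson's group}, Geom. Funct. Anal. 32 (2022).

\bibitem[Mon24]{MonodFlat} N.~Monod, \emph{Flatmates and the bounded cohomology of algebraic groups}, preprint, 2024.

\bibitem[MN23]{MN} N.~Monod and S.~Nariman, \emph{Bounded and unbounded cohomology of homeomorphism and diffeomorphism groups}, Invent. Math. 232 (2023).

\bibitem[NN59]{NN} B.~H.~Neumann and H.~Neumann, \emph{Embedding theorems for groups}, J. London Math. Soc. 34 (1959).

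\end{thebibliography}
\end{document}
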